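\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CL}{\mathcal{L}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Abstract isomorphisms of unitary groups]{Abstract isomorphisms of unitary groups and automorphism groups of $C^*$-algebras}
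\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Unitary groups, automorphism groups, Dye's theorem, automatic continuity, Lie isomorphisms}

\subjclass[2020]{46L05, 46L40, 46H40, 22E65}

\begin{abstract}
Let $A$ and $B$ be $C^*$-algebras having no irreducible representation of dimension one or two.
Suppose that $\theta:U(A)\to U(B)$ is an isomorphism of abstract groups.
We prove that there are a real-linear $*$-isomorphism $\Phi:A\to B$ and a homomorphism $\chi$ into the center of $U(B)$ with
$$
\theta(u)\ =\ \chi(u)\Phi(u)\qquad (u\in U(A)).
$$
This extends Dye's theorem on factors to $C^*$-algebras, without any hypothesis of separability, regularity or existence of projections.
Neither of the two excluded dimensions can be allowed.
In particular, a simple $C^*$-algebra is determined, up to isomorphism or anti-isomorphism, by its unitary group as an abstract group.
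If it is unital, it is also determined by its automorphism group.
\end{abstract}

\maketitle

\section{Introduction and Notations}

A unital $C^*$-algebra is spanned by its unitaries, and its product restricts to the group law on them.
The group law alone, however, says nothing obvious about sums or norms.
Dye discovered in 1955 that for factors it nevertheless determines both \cite{Dye}: setting aside some matrix algebras, two factors with isomorphic unitary groups are isomorphic or anti-isomorphic.

One is led to ask how much of a general $C^*$-algebra $A$ can be read from the abstract group $U(A)$.
The group cannot see the difference between $\mathrm i$ and $-\mathrm i$, so the best possible answer is that it determines $A$ as a real $C^*$-algebra.
Representations of small dimension are an obstruction even to this.

\begin{example}\label{eg:small}
(a) The groups $U(\mathbb C)$ and $U(C[0,1])$ are isomorphic.
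Indeed, each is the direct sum of $\mathbb Q/\mathbb Z$ and a rational vector space whose dimension is the continuum.

\smallskip\noindent
(b) Let $D$ be a type III factor with separable predual that is not anti-isomorphic to itself \cite{Connes}.
Then $D$ is a simple $C^*$-algebra and $M_2\otimes D\cong D$.
For $E=D$ or $E=D^{\op}$, let $A_E$ consist of the pairs
$$
(f,g)\ \in\ C([0,1],M_2\otimes D)\oplus C([0,1],M_2\otimes E)
$$
for which $f(0)$ and $g(0)$ are the same scalar matrix.
These two algebras have no one-dimensional representation.
Put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and let $\kappa:M_2\otimes D\to M_2\otimes D^{\op}$ be the conjugate-linear $*$-isomorphism $m\otimes d\mapsto J\bar mJ^*\otimes d^*$.
Since $J\bar uJ^*=\overline{\det u}\,u$ for every unitary $u\in M_2$, the formula
$$
(f,g)\ \mapsto\ \bigl(f,\ \det f(0)\cdot \kappa\circ g\bigr)
$$
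defines a group isomorphism from $U(A_D)$ onto $U(A_{D^{\op}})$.
The two algebras have no non-trivial central projections, so a real-linear $*$-isomorphism between them would be linear or conjugate-linear.
There is no such map, because all infinite dimensional simple quotients of $A_D$ are isomorphic to $D$, while $A_{D^{\op}}$ has both $D$ and $D^{\op}$ as quotients.
\end{example}

Dye's method turns the involutions of the group into projections, and the extensions of his theorem that follow it need many projections.
Al-Rawashdeh, Booth and Giordano \cite{ABG} combined this method with classification theory.
They showed that unital Kirchberg algebras in the UCT class are determined by their abstract unitary groups.
For simple unital AH-algebras of slow dimension growth and real rank zero, they recovered the ordered $K_0$-group from the abstract group, and the algebra from the topological group.
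Giordano and Sierakowski \cite{GS} proved analogues for general linear groups.

Other results assume that the map respects some analytic structure.
Sakai \cite{Sakai55} treated uniformly continuous isomorphisms for $AW^*$-algebras, Hatori and Moln\'ar \cite{HM} treated isometries, and Sarkowicz \cite{Sar} studied the maps on $K$-theory and traces induced by continuous homomorphisms.
Automatic continuity theorems were proved by Dowerk and Thom \cite{DT} for type II$_1$ factors, and by Chand and Robert \cite{CR} for special unitary groups of $C^*$-algebras under regularity hypotheses.
To our knowledge, the following problem has remained open, even for simple separable unital $C^*$-algebras.

\begin{problem}\label{prob}
Let $A$ and $B$ be $C^*$-algebras with no irreducible representation of dimension one or two.
If $U(A)$ and $U(B)$ are isomorphic as abstract groups, are $A$ and $B$ isomorphic as real $C^*$-algebras?
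\end{problem}

We answer this in the affirmative. More precisely, we prove the following.
\begin{enumerate}
\item For arbitrary $C^*$-algebras, every isomorphism between the groups of inner automorphisms is norm continuous (Theorem \ref{thm:cont}).
\item In the setting of Problem \ref{prob}, every isomorphism of the unitary groups is a real-linear $*$-isomorphism multiplied by a central homomorphism (Theorem \ref{thm:main} and Corollary \ref{cor:unitary}).
\item Two simple unital $C^*$-algebras with isomorphic automorphism groups are isomorphic or anti-isomorphic (Corollary \ref{cor:simple}).
\end{enumerate}

Our approach has parallels in the work of Leung, Ng and Wong \cite{LNW} on orthogonality preserving maps that are not assumed to be bounded.
They pass to a corner on which a suitable element has constant modulus.
They then compare an element with its reflection in a symmetry, so that the unwanted terms cancel exactly.
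Finally, they assemble the local identities in the bidual.
We use three loosely analogous devices, with products in place of sums.
The first two give Proposition \ref{prop:subgroup}, where the symmetry lives in the bidual and the algebra need not contain any projection.
The third gives Theorem \ref{thm:main}.
We borrow two classical ideas.
Deducing continuity from products of boundedly many conjugates goes back to van der Waerden \cite{vdW}, and underlies \cite{DT, CR}.
The computation with three projections in Proposition \ref{prop:Lie} follows Martindale \cite{Mar}.

We now fix our notation.
Throughout, $A$ and $B$ are non-zero $C^*$-algebras, not necessarily unital or separable, and $1$ is the identity of the multiplier algebra.
We write $A_{\sk}$ for the set of skew-adjoint elements and $U(A)$ for the group of unitaries in $1+A$.
The subgroup generated by $\{e^a:a\in A_{\sk}\}$ is $U_0(A)$.
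We put $[a,b]=(\ad a)(b)=ab-ba$ and $(u,v)=uvu^*v^*$.
A \emph{real $*$-homomorphism} is a real-linear, multiplicative, $*$-preserving map.
Such a map $\Phi$ is contractive, and it acts on unitaries by $1+a\mapsto 1+\Phi(a)$.

The group of (complex-linear) $*$-automorphisms of $A$ is $\Aut(A)$.
The images of $U(A)$ and $U_0(A)$ under $\Ad$ are $\Inn(A)$ and $\Inn_0(A)$.
For $\alpha\in\Aut(A)$ and $u\in U(A)$, set
$$
|\alpha|\ :=\ \|\alpha-\id\|\qquad\text{and}\qquad \osc(u)\ :=\ \sup_\pi\ \diam\sigma(\pi(u)),
$$
where $\pi$ runs through the irreducible representations of $A$.
Note that $|\cdot|$ is subadditive, and is invariant under inversion and conjugation.

Besides Kadison's transitivity theorem, we use three standard facts about derivations (see \cite[Sections 8.6 and 8.7]{Ped}).
Every $*$-derivation $\delta$ of $A$ equals $\ad k$ for a skew-adjoint $k\in A^{**}$ with $\|k\|\leq\|\delta\|$.
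If $A$ is a $W^*$-algebra, or is simple and unital \cite{Sakai68}, then $\delta$ is inner.
Every $\alpha\in\Aut(A)$ with $|\alpha|<2$ is the exponential of a $*$-derivation \cite{KR}.

\section{Automatic continuity of group isomorphisms}

The aim of this section is to detect in group-theoretic terms that an automorphism is far from the identity.
We begin with three elementary observations, of which the first two are well known.

\begin{lemma}\label{lem:basic}
(a) If $\Sigma$ is a subgroup of $\Aut(A)$ with $\sup_{\alpha\in\Sigma}|\alpha|<1$, then $\Sigma$ is trivial.

\smallskip\noindent
(b) $|\Ad v|\leq 2\osc(v)$ for every $v\in U(B)$.

\smallskip\noindent
(c) Suppose that $B$ has no one-dimensional representation.
If $\alpha_n\in\Aut(B)$ and $\sup_{u\in U_0(B)}\osc(\alpha_n(u)u^*)\to0$, then $|\alpha_n|\to0$.
\end{lemma}
\begin{proof}
(a) Let $c$ be the supremum.
The identity $2(\alpha-\id)=(\alpha^2-\id)-(\alpha-\id)^2$ gives $2c\leq c+c^2$, and so $c=0$.

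\smallskip\noindent
(b) If $\pi$ is irreducible and $\lambda\in\sigma(\pi(v))$, then $\|\pi(v)-\lambda\|\leq\osc(v)$.
Hence, $\|\pi(vbv^*-b)\|=\|[\pi(v)-\lambda,\pi(b)]\|\leq2\osc(v)\|b\|$ for all $b\in B$.

\smallskip\noindent
(c) Let $\pi_n$ be irreducible representations and $a_n\in B$ be self-adjoint contractions.
Put $x_n:=\pi_n(a_n)$ and $x_n':=\pi_n(\alpha_n(a_n))$.
It suffices to show that $\|x_n'-x_n\|\to0$ for all such choices.

The hypothesis, applied to $u=e^{\mathrm ia_n}$, gives $t_n\in[-\pi,\pi]$ with $\|e^{\mathrm ix_n'}-e^{\mathrm i(x_n+t_n)}\|\to0$.
We have $\sigma(x_n')\subseteq[-1,1]$ and $\sigma(x_n+t_n)\subseteq[-\pi-1,\pi+1]$.
Comparing the spectra of the two unitaries, we see that $\sigma(x_n+t_n)\subseteq[-2,2]$ for large $n$.
Apply a continuous function on the circle that sends $e^{\mathrm it}$ to $t$ for $|t|\leq2$. This yields
$$
\|x_n'-x_n-t_n\|\ \to\ 0 .
$$
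The same argument for $a_n^2$ gives real numbers $t_n'$ with $\|x_n'^2-x_n^2-t_n'\|\to0$.
Thus, $\|2t_nx_n+t_n^2-t_n'\|\to0$, and therefore $t_n\diam\sigma(x_n)\to0$.
This proves the claim when $\diam\sigma(x_n)\geq1$ for all $n$.

In general, as $\dim\pi_n\geq2$, transitivity gives self-adjoint contractions $b_n\in B$ with $\pm1\in\sigma(\pi_n(b_n))$.
The diameter of the spectrum is a seminorm on self-adjoint operators.
So one of the two elements $c_n=(b_n\pm a_n)/2$ satisfies $\diam\sigma(\pi_n(c_n))\geq1$.
The claim holds for $b_n$ and $c_n$, and hence for $a_n=\pm(2c_n-b_n)$.
\end{proof}

In the next proposition, a \emph{conjugate} of $v^{\pm1}$ means an element $gvg^*$ or $gv^*g^*$ with $g\in U_0(B)$.

\begin{proposition}\label{prop:subgroup}
For every $\delta>0$ there is an integer $k$, depending only on $\delta$, with the following property.
If $v\in U(B)$ and $\osc(v)>\delta$, then there is a non-central $z\in B_{\sk}$ such that every $e^{tz}$ $(t\in\mathbb R)$ is a product of $k$ conjugates of $v^{\pm1}$.
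\end{proposition}
\begin{proof}
Choose an irreducible representation $\pi$ and $\lambda,\mu\in\sigma(\pi(v))$ with $|\lambda-\mu|>\delta$.
Take non-negative continuous functions $f_1,f_2$ on the circle with $f_1(\lambda)=f_2(\mu)=1$, supported within distance $\delta/4$ of $\lambda$ and $\mu$ respectively.
Set
$$
X\ :=\ \overline{f_1(v)Bf_2(v)}\qquad\text{and}\qquad Y\ :=\ \{x-x^*:x\in X\}.
$$
Since $\pi$ is irreducible, $X\neq\{0\}$.
Moreover, $XX=\{0\}$, $XX^*X\subseteq X$ and $vXv^*=X$.
It follows that $\|x_1+x_2^*\|=\max(\|x_1\|,\|x_2\|)$ for $x_1,x_2\in X$.
In particular, $X+X^*$ is closed, and $x\mapsto x-x^*$ is a real-linear isometry from $X$ onto $Y$.

For $x\in X$, we have $\|vxv^*-\lambda\bar\mu x\|\leq\frac\delta2\|x\|$, while $|\lambda\bar\mu-1|>\delta$.
Hence, $\Ad v-\id$ is invertible on $X$, with inverse of norm at most $2/\delta$.
The same is then true of the real-linear operator
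$$
T:Y\to Y,\qquad Ty\ :=\ vyv^*-y.
$$

Let $C$ be the closed linear span of $X$, $X^*$, $XX^*$ and $X^*X$, which is a $C^*$-subalgebra of $B$.
Let $p\in B^{**}$ be the support projection of $f_1(v)$, and consider the symmetry $s:=1-2p$.
Conjugation by $s$ is $-\id$ on $X+X^*$, and is the identity on $XX^*$ and $X^*X$.
Consequently,
\begin{equation}\label{eqt:odd}
Y\ =\ \{c\in C_{\sk}:\ scs=-c\}.
\end{equation}
For $y\in Y$, write $y':=vyv^*$.
We multiply the commutator $(v,e^y)=e^{y'}e^{-y}$ by the inverse of its reflection in $s$, and obtain
$$
m(y)\ :=\ e^{y'}e^{-2y}e^{y'}\ =\ v\cdot(e^yv^*e^{-y})\cdot(e^{-y}ve^y)\cdot v^* .
$$
This is a product of four conjugates of $v^{\pm1}$.
It is also a unitary in $1+C$ with $s\,m(y)\,s=m(y)^{-1}$.
By \eqref{eqt:odd}, its logarithm belongs to $Y$ when $y$ is small.

Write $\frac12\log m(y)=Ty+Q(y)$.
Here $Q(y)$ is a fixed power series in the non-commuting variables $y'$ and $y$, with no terms of degree less than two.
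The series is majorized by $-\frac12\log(2-e^{4t})$.
So there are absolute constants $r_0,K>0$ such that $Q$ maps the closed $r$-ball of $Y$ into $Y$ with Lipschitz constant at most $Kr$, whenever $r\leq r_0$.
Fix $r:=\min(r_0,\delta/(4K))$.
If $y_0\in Y$ and $\|y_0\|\leq\delta r/4$, then
$$
y\ \mapsto\ T^{-1}(y_0-Q(y))
$$
maps the closed $r$-ball of $Y$ into itself and has Lipschitz constant at most $1/2$.
Its fixed point satisfies $m(y)=e^{2y_0}$.
Choose an integer $n\geq\pi/(\delta r)$.
Taking $n$-th powers, we conclude that $e^y$ is a product of $4n$ conjugates of $v^{\pm1}$ for every $y\in Y$ with $\|y\|\leq\pi/2$.

It remains to obtain a whole one-parameter group.
Pick $x\in X$ of norm one, with polar decomposition $x=w|x|$ in $B^{**}$.
Since $x^2=0$, there is a $*$-homomorphism $\iota:C_0(0,1]\otimes M_2\to B$ with $\iota(f\otimes e_{12})=wf(|x|)$, and these elements lie in $X$.
Let $f(t):=\frac\pi2\min(2t,1)$ and $g(t):=\max(2t-1,0)$.
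Define two elements of $Y$ by
$$
y\ :=\ \iota\left(f\otimes\begin{pmatrix}0&1\\-1&0\end{pmatrix}\right)
\qquad\text{and}\qquad
z\ :=\ \iota\left(g\otimes\begin{pmatrix}0&\mathrm i\\ \mathrm i&0\end{pmatrix}\right).
$$
Then $\|y\|=\pi/2$ and $z\neq0$.
On the support of $g$, the function $f$ is constantly $\pi/2$.
There the exponential of the first matrix function equals $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, which anticommutes with the second matrix.
Hence, $e^yze^{-y}=-z$.
In particular, $z$ is not central, and
$$
e^{tz}\ =\ \bigl(e^{tz/2}\,e^y\,e^{-tz/2}\bigr)\,e^{-y}\qquad(t\in\mathbb R).
$$
We may therefore take $k=8n$.
\end{proof}

\begin{theorem}\label{thm:cont}
Let $\Gamma$ be a subgroup of $\Aut(A)$, and let $\Lambda$ be a subgroup of $\Aut(B)$ containing $\Inn_0(B)$.
Suppose that either $\Lambda\subseteq\Inn(B)$ or $B$ has no one-dimensional representation.
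Then every group isomorphism $\theta:\Gamma\to\Lambda$ is norm continuous.
\end{theorem}
\begin{proof}
If not, there are $\gamma_n\in\Gamma$ with $|\gamma_n|\to0$ such that $\alpha_n:=\theta(\gamma_n)$ satisfies $\inf_n|\alpha_n|>0$.
We claim that, along a subsequence, there are $\delta>0$ and $v_n\in U(B)$ with
$$
\osc(v_n)>\delta,\qquad \Ad v_n\in\Lambda\qquad\text{and}\qquad|\theta^{-1}(\Ad v_n)|\leq2|\gamma_n|.
$$
If $\Lambda\subseteq\Inn(B)$, write $\alpha_n=\Ad v_n$ and use Lemma \ref{lem:basic}(b).
In the other case, Lemma \ref{lem:basic}(c) gives $u_n\in U_0(B)$ such that $v_n:=\alpha_n(u_n)u_n^*$ satisfies the first condition along a subsequence.
The other two hold because $\Ad v_n$ is the group commutator of $\alpha_n$ and $\Ad u_n$.

Let $k$ and $z_n$ be given by Proposition \ref{prop:subgroup}.
Then $\Sigma_n:=\{\theta^{-1}(\Ad e^{tz_n}):t\in\mathbb R\}$ is a non-trivial subgroup of $\Gamma$.
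Each of its elements is a product of $k$ conjugates of $\theta^{-1}(\Ad v_n)^{\pm1}$.
Thus, $|\gamma|\leq2k|\gamma_n|$ for all $\gamma\in\Sigma_n$.
For large $n$, this contradicts Lemma \ref{lem:basic}(a).
\end{proof}

\begin{remark}
Arguments of van der Waerden's type usually show that boundedly many conjugates of $v^{\pm1}$ cover a neighborhood of the identity, or the whole group.
This can fail for $C^*$-algebras without regularity properties (see the counterexamples in \cite{CR}).
For an isomorphism it is enough to cover one non-trivial subgroup.
That subgroup can be found inside a single cone over $M_2$, which is why $k$ does not depend on the algebra.
\end{remark}

\section{Isomorphisms in the absence of small representations}

In this section, we differentiate a group isomorphism and lift the resulting Lie homomorphism to an associative one.
A Lie homomorphism into derivations is blind to central elements, and the following lemma lets us dispose of them.

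\begin{lemma}\label{lem:gen}
Suppose that $A$ has no irreducible representation of dimension one or two.

\smallskip\noindent
(a) The closed real subalgebra $R$ generated by $\{[a,b]:a,b\in A_{\sk}\}$ is $A$.

\smallskip\noindent
(b) If $\Phi_1,\Phi_2:A\to B$ are real $*$-homomorphisms and $\Phi_1(a)-\Phi_2(a)$ is central for every $a\in A_{\sk}$, then $\Phi_1=\Phi_2$.
\end{lemma}
\begin{proof}
(a) The algebra $R$ is self-adjoint and invariant under $\ad a$ for $a\in A_{\sk}$.
So $S:=R\cap\mathrm iR$ is a complex $C^*$-subalgebra with $[A,S]\subseteq S$.
For $x,y\in S$ and $a,b\in A$, Herstein's identities \cite[Chapter 1]{Her}
$$
[x,y]a\ =\ [x,ya]-y[x,a]\qquad\text{and}\qquad b[x,y]a\ =\ [b,[x,y]a]+[x,y]ab
$$
show that $S$ contains the closed ideal $I$ generated by $[S,S]$.

Assume that $I\neq A$, and let $\rho$ be an irreducible representation of $A$ vanishing on $I$.
Then $\rho(S)$ is commutative.
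As $\dim\rho\geq3$, there is a self-adjoint $h\in A$ such that $\rho(h)$ has eigenvalues $1$, $2$ and $3$.
Functional calculus gives mutually orthogonal $e_1,e_2,e_3\in A_+$, and $d_j\in A_+$ with $e_jd_j=d_j$ and $\rho(d_j)\neq0$.
By irreducibility, there are $x\in d_1Ad_2$ and $y\in d_2Ad_3$ with $\rho(xy)\neq0$.
The elements
$$
x-x^*=[\mathrm ie_1,-\mathrm i(x+x^*)]\qquad\text{and}\qquad y-y^*=[\mathrm ie_2,-\mathrm i(y+y^*)]
$$
belong to $R$, and so does their product, which is $xy$.
Replacing $x$ by $\mathrm ix$, we see that $xy\in S$.
Thus, the commutative $C^*$-algebra $\rho(S)$ contains a non-zero element of square zero, which is impossible.

\smallskip\noindent
(b) The two maps agree on $[a,b]$ for $a,b\in A_{\sk}$, so part (a) applies.
\end{proof}

For a Hilbert space $H$, let $\mathcal Q(H):=\CL(H)/\mathbb C1$, and write $\dot y$ for the class of $y\in\CL(H)$.
This is a Lie algebra with involution.
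It is the dual of the space of trace class operators of trace zero, and its bracket is separately weak-*-continuous.

\begin{proposition}\label{prop:Lie}
Let $M$ be a $W^*$-algebra with no direct summand of type $I_1$ or $I_2$, and let $\dim H\geq2$.
Suppose that $L:M\to\mathcal Q(H)$ is a weak-*-continuous, $*$-preserving, complex-linear Lie homomorphism with weak-*-dense range.
Then $\dim H\geq3$, and there is a linear or conjugate-linear unital $*$-homomorphism $\phi:M\to\CL(H)$ such that $L(a)$ is the class of $\phi(a)$ for every $a\in M_{\sk}$.
\end{proposition}
\begin{proof}
If $y$ has finite rank and $[k,y]$ is a scalar, then $[k,y]=0$, because it has finite rank and trace zero.
Hence, $\mathcal Q(H)$ has trivial center, and $L(1)=0$.

Let $p\in M$ be a projection, and write $L(p)=\dot k$ with $k$ self-adjoint.
From $(\ad p)^3=\ad p$ and the density of the range, $(\ad k)^3y-(\ad k)y$ is a scalar for all $y\in\CL(H)$.
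It therefore vanishes when $y$ has rank one.
Building $y$ from approximate eigenvectors of $k$, we get $(\lambda-\mu)^3=\lambda-\mu$ for all $\lambda,\mu\in\sigma(k)$.
So $L(p)=\dot q$ for a projection $q$.

We claim that $L(p)\neq0$ if both $p$ and $1-p$ have central cover $1$.
Otherwise, the Lie ideal $\ker L$ contains every $x\in pM(1-p)$ and $y\in(1-p)Mp$.
It then contains $[a,xy]=[a,[x,y]]$ for $a\in pMp$.
The products $xy$ span a weak-*-dense subspace of $pMp$, so $L$ vanishes on $[pMp,pMp]$.
The same holds for $1-p$.
Thus, $L(M)$ is abelian, contrary to its density.

By the type decomposition, there are projections $p_1,p_2,p_3\in M$ with sum $1$, each having central cover $1$.
Write $L(p_i)=\dot q_i$ with projections $q_i\neq0,1$.
Each $[q_i,q_j]$ is a scalar whose compression to $q_i$ is zero, so the $q_i$ commute.
Their sum is a scalar, which must be $1$ or $2$.
Suppose first that it is $1$.
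Then the $q_i$ are mutually orthogonal, and $\dim H\geq3$.

Put $M_{ij}:=p_iMp_j$ and $N_{ij}:=q_i\CL(H)q_j$.
The map $L$ intertwines $\ad p_l$ with $\ad \dot q_l$ for $l=1,2,3$, and hence respects the decompositions into joint eigenspaces.
Thus, for $i\neq j$ and $x\in M_{ij}$, the class $L(x)$ has a unique representative $\phi(x)\in N_{ij}$.
Moreover, $\phi(M_{ij})$ is weak-*-dense in $N_{ij}$.

For $a\in M_{ii}$, the class $L(a)$ has a representative $y_1+y_2+y_3$ with $y_l\in N_{ll}$.
Let $j,l$ be the two indices other than $i$.
As $[a,M_{jl}]=\{0\}$, we have $y_jn=ny_l$ for $n\in\phi(M_{jl})$, and so for all $n\in N_{jl}$.
It follows that $y_j+y_l$ is a scalar multiple of $q_j+q_l$.
Therefore, $L(a)$ has a unique representative $\phi(a)\in N_{ii}$.
In this way, we obtain a unital $*$-preserving linear lifting $\phi:M\to\CL(H)$ of $L$ with $\phi(M_{ij})\subseteq N_{ij}$ for all $i,j$.

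To see that $\phi$ is multiplicative, it suffices to consider $x\in M_{ij}$ and $y\in M_{jl}$.
If $l\neq i$, then $xy=[x,y]$.
In this case $\phi(xy)$ and $\phi(x)\phi(y)=[\phi(x),\phi(y)]$ are representatives of $L(xy)$ in $N_{il}$, so they are equal.
If $l=i$, choose $m\notin\{i,j\}$.
The previous case gives
$$
\phi(xy)\phi(n)\ =\ \phi(xyn)\ =\ \phi(x)\phi(yn)\ =\ \phi(x)\phi(y)\phi(n)\qquad(n\in M_{im}).
$$
Since $\phi(M_{im})$ is weak-*-dense in $N_{im}$, we again have $\phi(xy)=\phi(x)\phi(y)$.

Finally, suppose that $q_1+q_2+q_3=2$.
Let $y^t$ denote the transpose with respect to an orthonormal basis.
Composing $L$ with the Lie automorphism induced by $y\mapsto-y^t$ replaces $q_i$ by $1-q_i^t$, and these projections have sum $1$.
The first case gives $\dim H\geq 3$ and a $*$-homomorphism $\psi$ lifting the composition.
The conjugate-linear $*$-homomorphism $\phi(a):=(\psi(a)^*)^t$ is then as required.
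\end{proof}

Call a subgroup $\Gamma$ of $\Aut(A)$ \emph{admissible} if it contains $\Inn_0(A)$ and all its elements in some norm neighborhood of $\id$ belong to $\Inn(A)$.
Every group between $\Inn_0(A)$ and $\Inn(A)$ is admissible.
If $A$ is a $W^*$-algebra, or is simple and unital, then so is every group between $\Inn_0(A)$ and $\Aut(A)$, by the facts recalled in the Introduction.

\begin{theorem}\label{thm:main}
Suppose that $A$ has no irreducible representation of dimension one or two, and that $B$ has no one-dimensional representation.
Let $\Gamma\subseteq\Aut(A)$ and $\Lambda\subseteq\Aut(B)$ be admissible groups, and let $\theta:\Gamma\to\Lambda$ be a group isomorphism (not assumed to be continuous).
There is a unique real $*$-isomorphism $\Phi:A\to B$ such that
$$
\theta(\gamma)\ =\ \Phi\circ\gamma\circ\Phi^{-1}\qquad(\gamma\in\Gamma).
$$
Moreover, $\pi\circ\Phi$ is linear or conjugate-linear for each irreducible representation $\pi$ of $B$.
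\end{theorem}
\begin{proof}
By Theorem \ref{thm:cont}, both $\theta$ and $\theta^{-1}$ are norm continuous.
For each $a\in A_{\sk}$, there is thus a bounded $*$-derivation $D(a)$ of $B$ with
\begin{equation}\label{eqt:D}
\theta(\Ad e^{ta})\ =\ e^{tD(a)}\qquad(t\in\mathbb R).
\end{equation}
The Lie--Trotter product and commutator formulas, together with the continuity of $\theta$, show that $D$ is a real-linear Lie homomorphism.
It is also bounded.
Indeed, for all $a$ in some ball around $0$, we have $\|e^{tD(a)}-\id\|<1/2$ for $t\in[0,1]$.
The function $t\mapsto\log e^{tD(a)}$ is analytic on $[0,1]$ and equals $tD(a)$ near $0$.
Hence, $\|D(a)\|=\|\log e^{D(a)}\|\leq\log2$.

Fix an irreducible representation $\pi$ of $B$ on $H_\pi$.
For $a\in A_{\sk}$, there is a skew-adjoint $k\in\CL(H_\pi)$ with $\|k\|\leq\|D(a)\|$ and $\pi\circ D(a)=(\ad k)\circ\pi$.
It is unique modulo scalars, and we set $L(a):=\dot k$.
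By complex linearity, $L$ extends to a bounded $*$-preserving Lie homomorphism from $A$ to $\mathcal Q(H_\pi)$.
As the target is a dual space, $L$ extends further to a weak-*-continuous map on $A^{**}$.
This extension is still a $*$-preserving Lie homomorphism, by separate continuity of the brackets.

We claim that $L$ has weak-*-dense range.
Let $b_1,b_2\in B_{\sk}$, and let $t>0$ be small.
Since $\Gamma$ is admissible, $\theta^{-1}(\Ad e^{tb_j})=\Ad v_j$ with $v_j\in U(A)$.
Now
$$
\|(v_1,v_2)-1\|\ =\ \|(\Ad v_1-\id)(v_2-1)\|\ \leq\ 2|\Ad v_1|,
$$
which tends to $0$ with $t$.
So $(v_1,v_2)=e^{a}$ for a small $a\in A_{\sk}$.
Put $b:=\log(e^{tb_1},e^{tb_2})$.
Then $e^{D(a)}=e^{\ad b}$, and both exponents are small.
Therefore $D(a)=\ad b$, so that $L(a)$ is the class of $\pi(b)$.
As $b/t^2\to[b_1,b_2]$, the class of $\pi([b_1,b_2])$ lies in the closure of $L(A)$.
By irreducibility, the weak-*-closure of $L(A)$ contains the classes of all commutators in $\CL(H_\pi)$.
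These span a weak-*-dense subspace, which proves the claim.

The algebra $A^{**}$ has no summand of type $I_1$ or $I_2$, since such a summand would give a non-zero representation of $A$ of dimension at most two.
Proposition \ref{prop:Lie} now shows that $\dim H_\pi\geq3$.
It also provides a linear or conjugate-linear $*$-homomorphism $\phi_\pi:A\to\CL(H_\pi)$ with $\pi\circ D(a)=(\ad\phi_\pi(a))\circ\pi$ for $a\in A_{\sk}$.

Let $\pi$ run through a complete set of inequivalent irreducible representations.
Regard $B$ as a subalgebra of $N:=\prod_\pi\CL(H_\pi)$, and put $\Phi:=(\phi_\pi)_\pi:A\to N$.
This is a real $*$-homomorphism, and \eqref{eqt:D} gives
\begin{equation}\label{eqt:impl}
\theta(\Ad e^a)(b)\ =\ e^{\Phi(a)}\,b\,e^{-\Phi(a)}\qquad(a\in A_{\sk};\ b\in B).
\end{equation}
We next show that $\Phi(A)\subseteq B$.
Let $a_1,a_2\in A_{\sk}$, and let $t>0$ be small.
Since $\Lambda$ is admissible, $\theta(\Ad e^{ta_j})=\Ad w_j$ with $w_j\in U(B)$.
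By \eqref{eqt:impl}, the unitary $w_j^*e^{t\Phi(a_j)}$ commutes with $B$, so it is central in $N$.
Central factors cancel in a commutator, and thus
$$
\bigl(e^{t\Phi(a_1)},e^{t\Phi(a_2)}\bigr)-1\ =\ (w_1,w_2)-1\ \in\ B.
$$
Dividing by $t^2$ and letting $t\to0$, we get $\Phi([a_1,a_2])\in B$.
Lemma \ref{lem:gen}(a) then gives $\Phi(A)\subseteq B$.

We have seen that $B$ has no irreducible representation of dimension one or two.
So the argument applies to $\theta^{-1}$ as well, and gives a real $*$-homomorphism $\Psi:B\to A$ with $\theta^{-1}(\Ad e^b)=\Ad e^{\Psi(b)}$ for $b\in B_{\sk}$.
For $a\in A_{\sk}$, we obtain $\Ad e^{t\Psi\Phi(a)}=\Ad e^{ta}$ for all $t$, so $\Psi\Phi(a)-a$ is central.
By Lemma \ref{lem:gen}(b), $\Psi\Phi=\id$.
In the same way, $\Phi\Psi=\id$.

Finally, let $\gamma\in\Gamma$ and $a\in A_{\sk}$.
Applying $\theta$ to the identity $\gamma\circ\Ad e^{ta}\circ\gamma^{-1}=\Ad e^{t\gamma(a)}$, we find that $\theta(\gamma)(\Phi(a))-\Phi(\gamma(a))$ is central.
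Hence, $\theta(\gamma)\circ\Phi=\Phi\circ\gamma$ by Lemma \ref{lem:gen}(b).
Any real $*$-isomorphism implementing $\theta$ satisfies \eqref{eqt:impl}, so uniqueness follows from the same lemma.
\end{proof}

Taking $G=U(A)$ and $G'=U(B)$ in the next corollary answers Problem \ref{prob}.

\begin{corollary}\label{cor:unitary}
Let $A$ and $B$ be as in Theorem \ref{thm:main}.
Suppose that $G$ and $G'$ are groups with $U_0(A)\subseteq G\subseteq U(A)$ and $U_0(B)\subseteq G'\subseteq U(B)$.
For every group isomorphism $\theta:G\to G'$, there are a real $*$-isomorphism $\Phi:A\to B$ and a homomorphism $\chi$ from $G$ to the center of $U(B)$ such that
$$
\theta(u)\ =\ \chi(u)\Phi(u)\qquad(u\in G).
$$
In particular, $U(A)\cong U(B)$ if and only if $A$ and $B$ are isomorphic as real $C^*$-algebras.
\end{corollary}
\begin{proof}
A unitary commutes with $U_0(A)$ exactly when it commutes with $A$.
So the center of $G$ is the kernel of $\Ad$ on $G$, and likewise for $G'$.
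Thus, $\theta$ induces an isomorphism between the admissible groups $\Ad G$ and $\Ad G'$.
Theorem \ref{thm:main} gives $\Phi$ with $\Ad\theta(u)=\Ad\Phi(u)$ for all $u\in G$.
Then $\chi(u):=\theta(u)\Phi(u)^*$ is central, and is therefore multiplicative in $u$.
Conversely, a real $*$-isomorphism maps $U(A)$ isomorphically onto $U(B)$.
\end{proof}

\begin{corollary}\label{cor:simple}
For simple $C^*$-algebras $A$ and $B$, the following are equivalent, where all groups are regarded as abstract groups.
\begin{enumerate}[\rm (i)]
\item $A$ is $*$-isomorphic to $B$ or to $B^{\op}$.
\item $U(A)\cong U(B)$.
\item $U_0(A)\cong U_0(B)$.
\item $\Inn(A)\cong\Inn(B)$.
\end{enumerate}
If $A$ and $B$ are unital, these conditions are also equivalent to $\Aut(A)\cong\Aut(B)$.
\end{corollary}
\begin{proof}
Condition (i) says that there is a linear or conjugate-linear $*$-isomorphism from $A$ onto $B$, and it implies all the others.

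Conversely, assume one of the group isomorphisms.
For a non-commutative algebra none of these groups is abelian, as the elements $y$ and $z$ in the proof of Proposition \ref{prop:subgroup} show.
We may thus assume that neither algebra is $\mathbb C$.
If both are $M_2$, there is nothing to prove.
Otherwise, after interchanging them if necessary, $A$ and $B$ satisfy the hypotheses of Theorem \ref{thm:main}.
That theorem, applied directly or after dividing by the centers as in Corollary \ref{cor:unitary}, gives a real $*$-isomorphism $\Phi$.
Every irreducible representation of $B$ is faithful, so $\Phi$ is linear or conjugate-linear.
\end{proof}

We close with an example showing that admissibility is needed in Theorem \ref{thm:main}.
Unlike the unitary group, the automorphism group need not determine a non-simple algebra.

\begin{example}
Let $H=\mathbb C^3\otimes\ell^2$, and put
$$
A\ :=\ \CK(H)+M_3\otimes1\qquad\text{and}\qquad B\ :=\ \CK(H)+1\otimes\CL(\ell^2).
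$$
Both algebras are unital and have no irreducible representation of dimension one or two.
They are not isomorphic as real $C^*$-algebras, since only $A$ is separable.
The Calkin algebra has trivial center, so each of $A$ and $B$ consists precisely of the operators that commute with the other modulo $\CK(H)$.
Hence, they have the same normalizer in the unitary group of $H$.
Every automorphism of either algebra preserves the essential ideal $\CK(H)$, and is thus implemented by an element of this normalizer, uniquely up to a scalar.
Consequently, $\Aut(A)\cong\Aut(B)$.
\end{example}

\end{document}
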